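\documentclass[oneside,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ip}{\mathsf{p}}
\newcommand{\is}{\mathsf{s}}
\newcommand{\itt}{\mathsf{t}}

\begin{document}

\title{Universal Torsion-Free Lattices in Products of Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T_d$ be the $d$-regular tree. We show that, for all sufficiently large $d$, the group $\Aut(T_d)\times\Aut(T_d)$ has a simple torsion-free uniform lattice which contains an isomorphic copy of every torsion-free uniform lattice of the same group. All of these copies have infinite index. In particular, there are simple lattices in products of trees which are not co-Hopfian, and there are pairwise incommensurable simple lattices each of which embeds in all the others. We also show that the bound on the valence is sharp.
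\end{abstract}

\maketitle

\section{Introduction}

This paper is about torsion-free uniform lattices acting on a fixed $2$-complex, and about how they are related when they fail to be commensurable. In dimension one the question does not arise. By Leighton's theorem \cite{Lei82}, extended by Bass and Kulkarni \cite{BK90}, all uniform lattices of a locally finite tree are commensurable up to conjugacy. In dimension two this is false. Forester \cite{For24} found incommensurable lattices in the Baumslag--Solitar complexes $X_{m,n}$, and Verma determined exactly when they occur.

\begin{theorem}[Verma \cite{Ver24}]
Let $m$ and $n$ be coprime. The torsion-free uniform lattices of $\Aut(X_{dm,dn})$ form infinitely many commensurability classes if some prime $p\leq d$ divides $mn$, and a single class otherwise.
\end{theorem}

The original source of incommensurable lattices is the product of two trees, through the work of Wise \cite{Wis07} and of Burger and Mozes \cite{BM00b}. Here the lattices include products of free groups, arithmetic groups and infinite simple groups. Let $T_d$ denote the $d$-regular tree. For large $d$, the vertex-transitive lattices of $T_d\times T_d$ alone form at least $d^{cd^2}$ commensurability classes, for some constant $c>0$ \cite{LLM23}. So no lattice can contain all the others with finite index. Our main result is that one lattice does contain all the others if the index is allowed to be infinite, and that this lattice can be simple.

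\begin{theorem}\label{main}
For every $d\geq 10^{21}$ there is a simple torsion-free uniform lattice $\Lambda_d<\Aut(T_d)\times\Aut(T_d)$ with the following property. Let $T$ and $T'$ be trees whose vertices have valence at most $d$, and let $\Gamma<\Aut(T)\times\Aut(T')$ be a torsion-free uniform lattice. Then $\Gamma$ is isomorphic to a subgroup of infinite index in $\Lambda_d$.

The isomorphism is induced by an equivariant embedding of a subdivision of $T\times T'$ onto a product of two subtrees of $T_d$.
\end{theorem}

We call a lattice with this property \emph{universal}. The quotient $Z_d=\Lambda_d\backslash(T_d\times T_d)$ is a square complex with four vertices and no non-trivial connected finite cover. Theorem \ref{main} says that each of the complexes $\Gamma\backslash(T\times T')$, however many cells it has, admits a local isometry to $Z_d$ after subdivision. In particular, it is homotopy equivalent to a covering space of $Z_d$. This is a substitute for the Leighton property, which $T_d\times T_d$ does not have. We have made no effort to lower the constant $10^{21}$.

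The theorem applies to $\Gamma=\Lambda_d$ itself, and the construction leaves a good deal of freedom.

\begin{corollary}\label{cor}
Let $d\geq 10^{21}$.
\begin{enumerate}
\item The simple lattice $\Lambda_d$ is isomorphic to a subgroup of infinite index in itself. In particular, it is not co-Hopfian.
\item The group $\Aut(T_d)\times\Aut(T_d)$ contains at least $2^{d^2/10}$ simple torsion-free uniform lattices which are pairwise abstractly incommensurable, and each of which embeds in every other.
\end{enumerate}
\end{corollary}

By contrast, irreducible lattices in centre-free semisimple Lie groups of higher rank without compact factors are co-Hopfian \cite{Pra76}. Products of free groups are of course not co-Hopfian, but we know of no earlier example among the simple lattices of a product of trees.

Finally, the hypothesis on the valence in Theorem \ref{main} is sharp.

\begin{theorem}\label{sharp}
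Every action of $\Lambda_d$ on a tree whose vertices have valence less than $d$ is trivial. Consequently $\Lambda_d$ embeds in $\Lambda_e$ if and only if $d\leq e$, and no uniform lattice in a product of two locally finite trees contains all the groups $\Lambda_d$.
\end{theorem}

The closest earlier results are the following. Burger and Mozes \cite[\S6]{BM00b} showed how to enlarge a given lattice to a virtually simple one by adding generators, a method developed further in \cite{Rad20,LLM23}. There the larger lattice depends on the given one and acts on trees of larger valence. In Theorem \ref{main} the target is fixed in advance and the valence does not increase. For a single regular tree, Shepherd \cite[Theorem 1.5]{She26} showed that each Burger--Mozes universal group has a uniform lattice containing a conjugate of every free uniform lattice. In that setting the inclusions have finite index.

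\subsection{Methods}
A vertex-transitive lattice in $T_d\times T_d$ can be described by a set of square tiles with labeled sides, in which any two adjacent sides determine the tile. These are the four-way deterministic tile sets of Kari and Papasoglu \cite{KP99}. We construct one such set which can simulate every finite quotient $X$ of a product of trees of valence at most $d$. Each edge of $X$ is replaced by a long word, and each square by a large tiled rectangle. Simulating tiles by large blocks of tiles is a standard idea in symbolic dynamics; see for instance \cite{DRS12}. Two difficulties are particular to our setting.

The first is that $X$ has arbitrarily many squares, while the tile set is fixed. We deal with this in Section \ref{sec:background}, using a linear rule over $\F_3$ of the kind found in \cite{Led78} and \cite{BDR16}. This rule can display any prescribed matrix inside a rectangle, and we use the matrix to store the list of squares of $X$.

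The second is that there are no spare letters. At a vertex of $X$ of valence $d$, every letter of the alphabet is the first letter of some word, including the letters that are supposed to do the simulating. We therefore write the words in \emph{dormant} letters, which interact with an arbitrary letter in a controlled way, and which become \emph{active} only after crossing two further letters. This is carried out in Section \ref{sec:programs}.

The tiles are defined in Section \ref{sec:construction}. Simplicity is proved in Section \ref{sec:simple}, by the method of Burger and Mozes; as in \cite{LLM23}, we start from a small lattice of Radu. The embeddings are constructed in Section \ref{sec:embedding}, and Section \ref{sec:consequences} contains the proofs of Corollary \ref{cor} and Theorem \ref{sharp}.

\section{Preliminaries}

All trees are locally finite and have at least one edge. By a \emph{uniform lattice} in $\Aut(T)\times\Aut(T')$ we mean a subgroup acting properly and cocompactly on the square complex $T\times T'$. If it is torsion-free then it acts freely. Edges in the direction of $T$ are \emph{horizontal} and edges in the direction of $T'$ are \emph{vertical}. A lattice is \emph{irreducible} if it is not virtually a direct product of two free groups.

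\subsection{Structure sets}
We follow \cite[\S2]{LLM23}, with a small change of notation.

\begin{definition}
Let $A$ and $B$ be finite sets of letters. A \emph{tile} is a subset $P\times Q$ of $A\times B$ in which $P$ and $Q$ each have one or two elements. The sets $P$ and $Q$ are its \emph{sides}, and $Q\times P$ is its \emph{transpose}. A \emph{structure set} is a partition $\mathcal S$ of $A\times B$ into tiles.
\end{definition}

We write tiles as $\{a,a'\}\times\{b,b'\}$, allowing $a=a'$ and $b=b'$. The group $\Delta(\mathcal S)$ has a horizontal generator $a$ for each $a\in A$ and a vertical generator $\overline b$ for each $b\in B$. Its defining relations are
\[
a^2=1,\qquad \overline b^{\,2}=1,\qquad a\,\overline b\,a'\,\overline{b'}=1\quad\text{for }\{a,a'\}\times\{b,b'\}\in\mathcal S .
\]
Let $\Delta(\mathcal S)^+$ be the subgroup of index $4$ given by words with an even number of horizontal generators and an even number of vertical generators. For $a\in A$, let $\ell_a$ be the involution of $B$ which sends $b$ to $b'$ whenever $\{a,a'\}\times\{b,b'\}\in\mathcal S$.

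\begin{proposition}[{\cite[\S2]{LLM23}, \cite[Lemma 3.1]{Rad20}}]\label{bmw}
The group $\Delta(\mathcal S)$ is a uniform lattice in $\Aut(T_{|A|})\times\Aut(T_{|B|})$ acting simply transitively on vertices. The $1$-skeleton of $T_{|A|}\times T_{|B|}$ is its Cayley graph, with horizontal edges labeled by $A$ and vertical edges by $B$. The subgroup $\Delta(\mathcal S)^+$ is torsion-free and preserves the bipartitions of both trees. The local action of $\Delta(\mathcal S)$ on the vertical tree is the subgroup of $\Sym(B)$ generated by the involutions $\ell_a$, and symmetrically for the horizontal tree.
\end{proposition}

Here the \emph{local action} is the permutation group which a vertex stabilizer induces on the edges at that vertex.

\subsection{Diagrams}
A \emph{diagram} is a rectangle, divided into unit squares, whose horizontal and vertical unit edges are labeled by $A$ and $B$ respectively, subject to the following rule. If a unit square has horizontal labels $a,a'$ and vertical labels $b,b'$, then $\{a,a'\}\times\{b,b'\}\in\mathcal S$. The mirror image of a diagram in a horizontal or vertical line is again a diagram. A word is \emph{reduced} if its consecutive letters are distinct.

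\begin{lemma}\label{diagrams}
Any two words placed on adjacent sides of a rectangle extend to a unique diagram. If one side of a diagram is reduced, then so is the opposite side.
\end{lemma}

\begin{proof}
Since $\mathcal S$ is a partition, two adjacent labels of a unit square determine the other two. This gives the first statement. Now take two unit squares, one on top of the other. If their right labels agree, then they determine the same tile, so their left labels agree. The second statement follows from this and the symmetric observations.
\end{proof}

\subsection{Results on lattices in products of trees}
We will use four known theorems. The first combines \cite[Propositions 3.3.1 and 3.3.2]{BM00a} with \cite[Theorem 4.1]{BM00b}; this formulation appears in \cite[\S2]{LLM23}.

\begin{theorem}[Burger--Mozes]\label{BM}
Suppose that $|A|,|B|\geq 6$, that $\Delta(\mathcal S)$ is irreducible, and that its local actions contain the alternating groups. Then every non-trivial normal subgroup of a finite index subgroup of $\Delta(\mathcal S)$ has finite index.
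\end{theorem}

\begin{theorem}[{Radu \cite[Theorem 5.5]{Rad20}; see also \cite[\S4]{LLM23}}]\label{Radu}
There is a structure set $\mathcal R$ with $|A|=4$ and $|B|=5$ such that $\Delta(\mathcal R)^+$ has trivial image in every finite quotient of $\Delta(\mathcal R)$.
\end{theorem}

\begin{theorem}[{Burger--Mozes--Zimmer \cite[Theorem 1.4.1]{BMZ09}}]\label{BMZ}
Every isomorphism between two irreducible uniform lattices of $\Aut(T_d)\times\Aut(T_d)$ with primitive local actions is induced by an automorphism of $T_d\times T_d$.
\end{theorem}

\begin{theorem}[{Shalom \cite[Theorem 0.7]{Sha00}}]\label{Shalom}
Let $H_1$ and $H_2$ be compactly generated locally compact groups, and let $\Lambda<H_1\times H_2$ be a cocompact lattice with dense projections. Suppose that $\Lambda$ acts on a tree with no invariant vertex, edge, end or pair of ends. Then on some invariant subtree the action extends to a continuous action of $H_1\times H_2$ which factors through one of the $H_i$.
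\end{theorem}

\section{Construction of the lattice}\label{sec:construction}

Fix $d\geq 10^{21}$. We define a structure set with $A=B=\Sigma$, where $\Sigma$ is an alphabet of $d$ letters.

\subsection{The alphabet}
Let $K=\{k_1,\dots,k_6\}$ and $K^+=K\cup\{k_0\}$. The elements of $K$ are called \emph{keys}. A \emph{key move} is one of the nine transpositions $(k_i\;k_j)$ with $1\leq i<j\leq 6$ and $j-i\leq 2$. We need four auxiliary sets.

\begin{itemize}
\item The set $I$ of \emph{instructions} has $60$ elements. There are $14$ \emph{permuting} instructions, named $\ip_0,\ip_1$, $\is_1,\dots,\is_5$ and $\itt_0,\dots,\itt_6$. There are $45$ \emph{conditional} instructions $(k,\rho)$, where $k\in K^+$ and $\rho$ is a key move fixing $k$. There is one further instruction, the \emph{signal}. The \emph{type} $\tau(\iota)$ of an instruction is $1$ for $\iota=\ip_1,\is_5$, and is $0$ otherwise.

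\item The set $Y$ of \emph{variants} has $30$ elements: the symbols $0$ and $1$, and the subsets of $K^+$ with one or two elements. We regard $0$ and $1$ as containing no keys.

\item Let $V=\F_3^{10}$. Since $60\cdot 30\cdot 21<3^{10}$, we can fix an injective map
\[
\zeta\colon I\times Y\times\{W\subset K: 1\leq |W|\leq 2\}\longrightarrow V .
\]

\item The set of \emph{backgrounds} is $G=V^2\times V\times\{0,1\}\times\Z/2\times\Z/2$. We write its elements as $(u,r,m,\varepsilon,\eta)$, with $u=(u_1,u_2)$.
\end{itemize}

Now put
\[
D=I\times G,\qquad D'=D\times Y,\qquad E=\{0,1\}\times V\times G,
\]
and
\[
\Sigma=K^+\sqcup D\sqcup D'\sqcup E\sqcup F .
\]
The first four sets have fewer than $2\cdot 10^{20}$ elements in total. The size of $F$ is chosen so that $|\Sigma|=d$, and hence $|F|\geq 4d/5$.

The letters of $D$, $E$ and $F$ are called \emph{dormant}, \emph{active} and \emph{free}, respectively. For $x=(\iota,g)\in D$ we put $\tau(x)=\tau(\iota)$, and we write $x^v$ for $(x,v)\in D'$. The \emph{family} of $x$ is $\{x\}\cup\{x^v:v\in Y\}$. Let $D^0=\{x^0:x\in D\}$.

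\subsection{The involutions}
Fix the following involutions of $\Sigma$.
\begin{itemize}
\item For $i=0,1$, the involution $\kappa_i$ exchanges $x$ and $x^i$ for every $x\in D$, and fixes all other letters.
\item The involutions $\sigma_1,\sigma_2,\sigma_3$ are supported on $F$ and generate $\Sym(F)$. For example, identify $F$ with a cyclic group and take $j\mapsto -j$, $j\mapsto 1-j$ and $(0\;1)$.
\item The involution $\sigma_4$ exchanges each letter of $E\cup(D'\setminus D^0)$ with a free letter, and $\sigma_5$ exchanges each letter of $D^0$ with a free letter. They fix all remaining letters. Each of them fixes some free letter, because $|F|>d/2$.
\item The involution $\theta_0$ transposes $k_0$ with a free letter, and $\theta_i=(k_{i-1}\;k_i)$ for $1\leq i\leq 6$.
\end{itemize}
To each instruction $\iota$ we assign a permutation $\pi_\iota$ of $\Sigma$:
\[
\pi_{\ip_i}=\kappa_i,\qquad \pi_{\is_i}=\kappa_0\sigma_i\ \ (1\leq i\leq 4),\qquad \pi_{\is_5}=\kappa_1\sigma_5,\qquad \pi_{\itt_i}=\kappa_0\theta_i ,
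\]
and $\pi_\iota=\kappa_0$ if $\iota$ is conditional or is the signal. In each product the two factors have disjoint supports. So each $\pi_\iota$ is an involution, and the following hold.
\begin{enumerate}
\item[(P1)] For every $y\in D$, the set $\{y,y^{\tau(\iota)}\}$ is an orbit of $\pi_\iota$.
\item[(P2)] An orbit of $\pi_\iota$ meets at most one family. If it meets a family, then it misses $K^+$.
\end{enumerate}
By (P2) we can define the \emph{variant} of an orbit $O$ of $\pi_\iota$ as
\[
v(O)=\begin{cases}
O\cap K^+ & \text{if this set is non-empty,}\\
\tau(y) & \text{if $O$ meets the family of $y\in D$,}\\
0 & \text{otherwise.}
\end{cases}
\]
Finally, for $\iota\in I$ and $v\in Y$ we define $\rho_{\iota,v}\in\Sym(K)$ and $c_{\iota,v}\in\{0,1\}$ as follows. If $\iota=(k,\rho)$ is conditional and $v=\{k\}$, then $\rho_{\iota,v}=\rho$. In all other cases $\rho_{\iota,v}$ is the identity. If $\iota$ is the signal and $v=\{k_0\}$, then $c_{\iota,v}=1$. In all other cases $c_{\iota,v}=0$.

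\begin{lemma}\label{generation}
The involutions $\pi_\iota$, for $\iota\in\{\ip_0,\ip_1,\is_1,\dots,\is_5,\itt_0\}$, generate $\Sym(\Sigma\setminus K)$. Some word of odd length in them represents the identity. Together with $\pi_{\itt_1},\dots,\pi_{\itt_6}$ they generate $\Sym(\Sigma)$.
\end{lemma}

\begin{proof}
The group they generate fixes $K$ pointwise, and it contains $\kappa_0$, $\theta_0$ and all the $\sigma_i$. So it contains $\Sym(F)$. Recall that the symmetric groups of two overlapping sets generate the symmetric group of their union. Conjugating $\Sym(F)$ by $\sigma_4$, $\sigma_5$ and $\theta_0$, we obtain $\Sym(\Sigma\setminus(K\cup D))$. Conjugating this by $\kappa_0$, we obtain $\Sym(\Sigma\setminus K)$. Adding $\theta_1,\dots,\theta_6$ gives $\Sym(\Sigma)$.

If all relations had even length, there would be a homomorphism $\Sym(\Sigma\setminus K)\to\Z/2$ which is non-trivial on every generator. It would have to be the sign. But $\kappa_0$ and $\kappa_0\theta_0$ have opposite signs.
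\end{proof}

\subsection{The tiles}
We take the following tiles in $\Sigma\times\Sigma$.

\begin{enumerate}
\item[(T1)] For $x=(\iota,g)\in D$ and each orbit $O$ of $\pi_\iota$, the tile
\[
\{x,\,x^{v(O)}\}\times O .
\]

\item[(T2)] For $x=(\iota,g)\in D$, $v\in Y$, and each orbit $W\subset K$ of $\rho_{\iota,v}$ which is disjoint from $v$, the tile
\[
\bigl\{x^v,\,(c_{\iota,v},\,\zeta(\iota,v,W),\,g)\bigr\}\times W .
\]

\item[(T1$'$)] The transposes of the tiles (T1).

\item[(T2$'$)] The transposes of the tiles (T2).

\item[(T3)] Let
\[
a=\bigl(c,z,(u,r,m,\varepsilon,\eta)\bigr),\qquad b=\bigl(c',z',(u',r',m',\varepsilon',\eta')\bigr)
\]
be active letters with $\eta=\varepsilon'$ and $\eta'=\varepsilon$. Put $R=r'+mu_1$ and
\begin{align*}
a^+&=\bigl(c,\ z+c'R,\ (u+u',\,r,\,m,\,\varepsilon,\,\eta+1)\bigr),\\
b^+&=\bigl(c',\ z'+cmu_2,\ (u'-u,\,R,\,m',\,\varepsilon',\,\eta'+1)\bigr).
\end{align*}
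We take the tile $\{a,a^+\}\times\{b,b^+\}$.

\item[(T4)] The tiles of any partition of $F\times F$ into tiles which contains a copy of the structure set $\mathcal R$ of Theorem \ref{Radu}.

\item[(T5)] The tiles $\{a\}\times\{b\}$, for all pairs $(a,b)$ not covered so far.
\end{enumerate}

\begin{proposition}\label{partition}
These tiles form a structure set $\mathcal S$.
\end{proposition}

\begin{proof}
We must show that two tiles which meet are equal.

For two tiles (T1), this holds because the orbits of $\pi_\iota$ partition $\Sigma$. For two tiles (T2) it holds for the same reason, together with the injectivity of $\zeta$.

Consider a pair of letters in a tile (T3). Comparing $\eta$ with $\varepsilon'$ tells us whether the first letter is $a$ or $a^+$. Comparing $\eta'$ with $\varepsilon$ tells us whether the second is $b$ or $b^+$. The entries $c,c',r,m,m',\varepsilon,\varepsilon'$ do not change. We know one of $u,\,u+u'$ and one of $u',\,u'-u$, and in characteristic $3$ this determines $u$ and $u'$. We then recover $r'$ and $R$, and finally $z$ and $z'$. So the pair determines the tile.

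The tiles of the different kinds lie in the following sets:
\[
\begin{array}{lll}
\text{(T1)}\ \ (D\cup D')\times\Sigma, &\quad \text{(T2)}\ \ (D'\cup E)\times K, &\quad \text{(T3)}\ \ E\times E,\\[2pt]
\text{(T1$'$)}\ \ \Sigma\times(D\cup D'), &\quad \text{(T2$'$)}\ \ K\times(D'\cup E), &\quad \text{(T4)}\ \ F\times F.
\end{array}
\]
Up to transposition, it remains to compare (T1) with (T2), and (T1) with (T1$'$).

Suppose $(x^v,k)$ lies in a tile (T1), with $k\in K$. Then $v=v(O)$ for an orbit $O$ containing $k$, so $k\in v$. Hence $(x^v,k)$ lies in no tile (T2).

Suppose $(a,b)$ lies both in $\{x,x^{v(O)}\}\times O$ and in $O'\times\{y,y^{v(O')}\}$. Then $O$ meets the family of $y$, so $v(O)=\tau(y)$. In the same way $v(O')=\tau(x)$. Thus $b\in\{y,y^{\tau(x)}\}$, and (P1) gives $O=\{y,y^{\tau(x)}\}$. Likewise $O'=\{x,x^{\tau(y)}\}$. So both tiles are equal to $\{x,x^{\tau(y)}\}\times\{y,y^{\tau(x)}\}$.
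\end{proof}

\begin{definition}
We put $\Delta=\Delta(\mathcal S)$ and $\Lambda_d=\Delta^+$.
\end{definition}

By Proposition \ref{bmw}, $\Lambda_d$ is a torsion-free uniform lattice in $\Aut(T_d)\times\Aut(T_d)$. It depends on the choice made in (T4), and everything below holds for every choice. We record one more property of the tiles.

\begin{lemma}\label{slow}
If $\{k_i,b\}$ is a side of a tile of $\mathcal S$ and $i\geq 1$, then $b=k_j$ for some $j\geq 0$ with $|i-j|\leq 2$.
\end{lemma}

\begin{proof}
A side containing a key is a single letter, an orbit of some $\pi_\iota$, or an orbit of a key move.
\end{proof}

\section{Simplicity of the lattice}\label{sec:simple}

\begin{proposition}\label{residual}
The subgroup $\Lambda_d$ has trivial image in every finite quotient of $\Delta$.
\end{proposition}

\begin{proof}
Let $x=(\iota,g)\in D$ and $b\in\Sigma$, and let $v$ be the variant of the $\pi_\iota$-orbit of $b$. The tiles (T1) and (T1$'$) give the relations
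\begin{equation}\label{rel}
\overline{\pi_\iota b}=x\,\overline b\,x^v,\qquad\qquad \pi_\iota b=\overline x\,b\,\overline{x^v}.
\end{equation}
From now on we work in a fixed finite quotient of $\Delta$. Each step is valid with the roles of horizontal and vertical generators exchanged.

\emph{Step 1: free letters.} By Theorem \ref{Radu}, there are two distinct free letters whose vertical generators are equal. For $\iota=\is_1,\is_2,\is_3$, all orbits of $\pi_\iota$ in $F$ have variant $0$. So \eqref{rel} shows that the equivalence relation $\overline b=\overline{b'}$ on $F$ is invariant under $\sigma_1,\sigma_2,\sigma_3$, hence under $\Sym(F)$. Therefore all vertical free generators are equal to a single element $\beta$. Likewise all horizontal free generators are equal to a single element $\alpha$. Any tile (T4) shows that $\alpha$ and $\beta$ commute.

Every $\pi_\iota$ has an orbit contained in $F$. Applying \eqref{rel} to this orbit, we get
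\begin{equation}\label{rel2}
x\,\beta\,x^0=\beta\quad\text{ and }\quad\overline x\,\alpha\,\overline{x^0}=\alpha\qquad\text{for all }x\in D .
\end{equation}

\emph{Step 2: families of type $0$.} Let $y\in D$ have type $0$, and let $v\in Y$. For $\iota=\is_4$ or $\iota=\is_5$, the letter $y^v$ forms a $\pi_\iota$-orbit with a free letter, and this orbit has variant $0$. Taking $x=(\iota,g)$ for any $g$, we get $\overline{y^v}=x\beta x^0=\beta$ from \eqref{rel} and \eqref{rel2}. Then \eqref{rel2} gives $\overline y=\alpha\beta\alpha=\beta$. So all vertical generators in the family of $y$ are equal to $\beta$, and all horizontal ones are equal to $\alpha$.

\emph{Step 3: the remaining letters.} By Step 2, if $\iota$ has type $0$ then \eqref{rel} reads $\overline{\pi_\iota b}=\alpha\overline b\alpha$. Hence the set $\{b:\overline b=\beta\}$ is invariant under $\pi_{\is_4}$ and under all the $\pi_{\itt_i}$. It contains $F$, so it contains $K^+\cup E\cup(D'\setminus D^0)$. The horizontal generators of these letters are likewise equal to $\alpha$.

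Now let $x=(\iota,g)\in D$ be arbitrary. The $\pi_\iota$-orbit of $k_6$ lies in $K$, so its variant $v$ is not $0$. Thus \eqref{rel} gives $\beta=x\beta x^v=x\beta\alpha$, and so $x=\alpha$. By \eqref{rel2} also $x^0=\alpha$. In the same way $\overline x=\overline{x^0}=\beta$.

We have shown that all horizontal generators are equal to $\alpha$ and all vertical generators are equal to $\beta$. These elements commute and have square $1$, so $\Delta^+$ has trivial image.
\end{proof}

\begin{corollary}\label{simple}
The group $\Lambda_d$ is simple. Its local actions on both trees contain $\Alt(d)$ at every vertex.
\end{corollary}

\begin{proof}
For $x=(\iota,g)\in D$ we have $\ell_x=\pi_\iota$, and the same holds in the other direction. By Lemma \ref{generation} and Proposition \ref{bmw}, both local actions of $\Delta$ are $\Sym(d)$. Those of $\Lambda_d$ have index at most $2$ in $\Sym(d)$.

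By Proposition \ref{residual}, $\Delta$ is not residually finite, so it is irreducible. Theorem \ref{BM} now shows that a non-trivial normal subgroup of $\Lambda_d$ has finite index. It then contains a finite index normal subgroup of $\Delta$, and so it equals $\Lambda_d$ by Proposition \ref{residual}.
\end{proof}

\section{Programs}\label{sec:programs}

In this section we describe what happens when a word of dormant letters crosses a word of length two. Only the tiles (T1) and (T2) are involved, so all the statements remain true after transposition.

\begin{definition}
A \emph{state} is a pair $(b,k)\in\Sigma\times K$ with $b\neq k$. An instruction $\iota$ is \emph{safe} at $(b,k)$ if $\pi_\iota b\neq k$. In that case put
\[
O=\{b,\pi_\iota b\},\qquad v=v(O),\qquad W=\{k,\rho_{\iota,v}k\}.
\]
We define $\iota(b,k)=(\pi_\iota b,\,\rho_{\iota,v}k)$. The \emph{output} of $\iota$ at $(b,k)$ is
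\[
\bigl(c_{\iota,v},\,\zeta(\iota,v,W)\bigr)\in\{0,1\}\times V .
\]
\end{definition}

Note that the first entry of the output is $1$ exactly when $\iota$ is the signal and $b=k_0$.

\begin{lemma}\label{onestep}
Suppose that $\iota$ is safe at $(b,k)$, with output $(c,z)$. Let $M$ be odd and let $g_1,\dots,g_M\in G$. Consider the diagram with bottom side $(\iota,g_1)\cdots(\iota,g_M)$ whose left side, read upwards, is $(b,k)$. Its right side is $\iota(b,k)$, which is a state. Its top side is $(c,z,g_1)\cdots(c,z,g_M)$.
\end{lemma}

\begin{proof}
Since $k\notin O$, we have $k\notin v$. If $\rho_{\iota,v}$ is not the identity, then $v$ is a single letter fixed by $\rho_{\iota,v}$. In either case $W$ is disjoint from $v$. As $O\cap K\subset v$, the sets $O$ and $W$ are disjoint. So $\iota(b,k)$ is a state, $\iota$ is safe at it, and it has the same $O$, $v$ and $W$ as $(b,k)$. In particular, $\iota$ sends it back to $(b,k)$ with the same output.

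The column above the letter $x=(\iota,g_j)$ therefore consists of the tile $\{x,x^v\}\times O$ from (T1), followed by the tile $\{x^v,(c,z,g_j)\}\times W$ from (T2). The two states alternate from one column to the next, and $M$ is odd.
\end{proof}

A \emph{configuration} is a family of $d$ states, indexed by a fixed set of size $d$, whose first entries are all distinct. A \emph{program} is a finite sequence of instructions. It \emph{carries} one configuration to another if it does so when its instructions are applied in order to each state, and each instruction is safe at all $d$ current states.

\begin{proposition}\label{control}
There is an integer $L$ such that any configuration can be carried to any other by a program of length exactly $L$ which does not contain the signal.
\end{proposition}

\begin{proof}
If $\pi_\iota$ fixes $K$ pointwise, then $\iota$ is safe at every state. This covers all instructions other than $\itt_1,\dots,\itt_6$. We can perform three operations.

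(1) By Lemma \ref{generation}, we can apply any element of $\Sym(\Sigma\setminus K)$ to the first entries, leaving the second entries unchanged.

(2) We can change the second entry of any one state $(b,k')$ to any key other than $b$, leaving everything else unchanged. To see this, note that the conditional instruction $(k,\rho)$, followed by $\ip_0$, applies $\rho$ to the second entry of the state with first entry $k$, and has no other effect. If $b\in K$ we take $k=b$. If $b\notin K$ we take $k=k_0$, and use (1) to move $b$ to $k_0$ and back. In both cases we can apply any key move which fixes $b$. This is enough, because the graph on $K$ whose edges are the key moves is connected, and remains so when any one vertex is deleted.

(3) For $1\leq i\leq 6$, we can apply $\theta_i$ to the first entries. First use (2) on the two states with first entries $k_{i-1}$ and $k_i$, to move their second entries out of $\{k_{i-1},k_i\}$. Then $\itt_i$ is safe at all $d$ states. Apply $\itt_i$ followed by $\ip_0$.

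Using (1) and (3) we can permute the first entries arbitrarily, and then (2) corrects the second entries. So any two configurations are joined by a program without the signal. The program $\ip_0\ip_0$ and the odd word of Lemma \ref{generation} both fix every configuration. Appending copies of them, we can reach every sufficiently large length. There are only finitely many configurations, so one length $L$ works for all pairs.
\end{proof}

\section{Diagrams of active letters}\label{sec:background}

We now show that the tiles (T3) can store two arbitrary matrices in the backgrounds of a diagram. The $\{0,1\}$-entries of the active letters then select one column of the first matrix and one row of the second.

\begin{lemma}\label{independent}
Let $\xi=(t+1)/(t-1)\in\F_3(t)$, and let $M\geq N\geq 1$. The $N^2$ elements $\xi^{jM}t^q$, for $0\leq j,q<N$, are linearly independent over $\F_3$.
\end{lemma}

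\begin{proof}
Consider a sum $\sum_j\xi^{jM}P_j(t)$, where the $P_j$ are polynomials of degree less than $N$, not all zero. Let $j$ be least with $P_j\neq0$. The function $\xi$ has a simple zero at $t=-1$. So the $j$th term vanishes there to order less than $(j+1)M$, while the later terms vanish to order at least $(j+1)M$. Hence the sum is non-zero.
\end{proof}

Below, $p$ ranges over $0\leq p<NM$ and $q$ over $0\leq q<N$. We write $[p]=\lfloor p/M\rfloor$, and $\delta$ is the Kronecker symbol. Sides of diagrams are read from left to right and from bottom to top.

\begin{proposition}\label{mask}
Let $M\geq N\geq 1$, and let $\mu,\nu\colon\{0,\dots,N-1\}^2\to V$ be any functions. There are four sequences of backgrounds $(g_p^{\mathrm{bot}})$, $(g_p^{\mathrm{top}})$, $(g_q^{\mathrm{left}})$, $(g_q^{\mathrm{right}})$, each with consecutive terms distinct, which have the following property. For every $n\in\{0,\dots,N-1\}$ and all $z_0,\dots,z_{N-1},z'_0,\dots,z'_{N-1}\in V$, there is a diagram of width $NM$ and height $N$ whose sides have the letters
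\[
\begin{array}{llll}
\text{bottom:}&\bigl(\delta_{[p],n},\ z_{[p]},\ g_p^{\mathrm{bot}}\bigr),\quad&
\text{top:}&\bigl(\delta_{[p],n},\ z_{[p]}+\mu([p],n),\ g_p^{\mathrm{top}}\bigr),\\[4pt]
\text{left:}&\bigl(\delta_{q,n},\ z'_q,\ g_q^{\mathrm{left}}\bigr),&
\text{right:}&\bigl(\delta_{q,n},\ z'_q+\nu(n,q),\ g_q^{\mathrm{right}}\bigr).
\end{array}
\]
\end{proposition}

\begin{proof}
Put $\mu(-1,q)=0$. By Lemma \ref{independent}, there is an $\F_3$-linear map $\lambda\colon\F_3(t)\to V^2$ with
\[
\lambda(\xi^{jM}t^q)=\bigl(\mu(j,q)-\mu(j-1,q),\ \nu(j,q)\bigr)\qquad\text{for }0\leq j,q<N .
\]
For all integers $p,q\geq0$ define
\[
u(p,q)=\lambda(\xi^pt^q),\qquad u'(p,q)=\lambda\bigl(\xi^pt^q(t-1)\bigr).
\]
Since $\xi(t-1)=t+1=(t-1)-1$ in characteristic $3$, we have
\[
u(p,q+1)=u(p,q)+u'(p,q),\qquad u'(p+1,q)=u'(p,q)-u(p,q).
\]
Let $m(p)=1$ if $M$ divides $p$, and $m(p)=0$ otherwise. Define $r'(0,q)=0$ and $r'(p+1,q)=r'(p,q)+m(p)u_1(p,q)$. The sum telescopes, and gives
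\begin{equation}\label{register}
r'(p+1,q)=\mu([p],q)
\end{equation}
for $0\leq p<NM$ and $0\leq q<N$.

In the rectangle $[0,NM]\times[0,N]$, give the horizontal and the vertical unit edge starting at $(p,q)$ the backgrounds
\[
\bigl(u(p,q),\,0,\,m(p),\,p,\,q\bigr)\qquad\text{and}\qquad\bigl(u'(p,q),\,r'(p,q),\,0,\,q,\,p\bigr),
\]
respectively, where the last two entries are taken modulo $2$. Around each unit square these backgrounds obey the rule (T3), with $a$ at the bottom and $b$ on the left. Let the four sequences be the backgrounds on the four sides. They depend only on $\mu$ and $\nu$. Consecutive terms differ in the entry $\varepsilon$.

Now place the given letters on the bottom and left sides, and fill in the diagram. All its unit squares are tiles (T3), and the backgrounds are those just defined. The $\{0,1\}$-entries are constant along columns and rows. By \eqref{register}, crossing row $q$ adds $\delta_{q,n}\,\mu([p],q)$ to the $V$-entry of the horizontal letter in column $p$. The total is $\mu([p],n)$. Crossing column $p$ adds $\delta_{[p],n}\,m(p)\,u_2(p,q)$ to the $V$-entry of the vertical letter in row $q$. The total is $u_2(nM,q)=\nu(n,q)$.
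\end{proof}

\section{The embedding theorem}\label{sec:embedding}

Let $T$, $T'$ and $\Gamma$ be as in Theorem \ref{main}. Replace both trees by their barycentric subdivisions; the valences are still at most $d$. Orient each edge from an original vertex towards a midpoint, and let $X=\Gamma\backslash(T\times T')$.

The orientations descend to the finite square complex $X$. Every square of $X$ has four distinct vertices, and it has a well-defined bottom, top, left and right side. A horizontal edge of $X$ is either the bottom side of all squares containing it, or the top side of all of them. Accordingly we call it a \emph{bottom edge} or a \emph{top edge}. In the same way each vertical edge is a \emph{left edge} or a \emph{right edge}.

\begin{proposition}\label{labeling}
The edges of $X$ can be labeled by reduced words over $\Sigma$ so that the following hold.
\begin{enumerate}
\item All horizontal words have the same length, and so do all vertical words. Both lengths are at least $2$.
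\item At each vertex, the horizontal words read away from the vertex have distinct first letters, and so do the vertical words.
\item The four words around each square of $X$ are the sides of a diagram.
\end{enumerate}
\end{proposition}

\begin{proof}
The diagram for a square will be made of nine pieces: four corners, four strips and a center.

\emph{Step 1: the ends of the edges.} At each vertex of $X$, assign distinct letters to the horizontal edges, and distinct letters to the vertical edges. This is possible because there are at most $d$ of each. If an end of an edge has received the letter $a$, its \emph{end word} is the state $(a,k_6)$, or $(k_6,k_5)$ in the case $a=k_6$. End words are read away from the vertex.

\emph{Step 2: the corners.} At each corner of a square $C$, the two end words determine a $2\times2$ diagram, which we place in that corner. It has two \emph{inner} sides, opposite to the end words. We read each inner side starting from the boundary of $C$.

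The inner sides are states. Indeed, they are reduced by Lemma \ref{diagrams}. Their second letters are obtained from $k_5$ or $k_6$ by crossing two tiles, so they lie in $K$ by Lemma \ref{slow}.

Let $e$ be an edge of $C$. The corner diagrams at the initial and terminal ends of $e$ each have one inner side perpendicular to $e$. Call these states $\mathrm{in}(e,C)$ and $\mathrm{out}(e,C)$.

Fix $e$ and let $C$ vary over the squares containing $e$. We claim that the states $\mathrm{in}(e,C)$ have distinct first entries. Suppose that $e$ is horizontal, with initial end word $(a,k)$. Distinct squares $C$ contain distinct vertical edges at the initial vertex of $e$, and these edges received distinct letters $b$. The first entry of $\mathrm{in}(e,C)$ is $\ell_k\ell_a(b)$, and the claim follows. The same argument applies to $\mathrm{out}(e,C)$, and to vertical edges. By adding extra states if necessary, we extend the two families to configurations $\mathrm{in}(e)$ and $\mathrm{out}(e)$.

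\emph{Step 3: the programs.} Let $C_1,\dots,C_h$ be the squares of $X$, and let $L$ be as in Proposition \ref{control}. Put
\[
N=(h+1)L+h,\qquad n_i=i(L+1)-1\quad(1\leq i\leq h).
\]
The positions $n_1,\dots,n_h$ separate $\{0,\dots,N-1\}$ into $h+1$ blocks of length $L$. For each edge $e$ we choose a program $\iota_0^e,\dots,\iota_{N-1}^e$ carrying $\mathrm{in}(e)$ to $\mathrm{out}(e)$, as follows.
\begin{itemize}
\item The instruction in position $n_i$ is the signal if $C_i$ contains $e$, and is $\ip_0$ otherwise. These instructions are safe at every state.
\item The blocks are filled, using Proposition \ref{control}, by programs without the signal. We arrange that whenever $C_i$ contains $e$, the state indexed by $C_i$ has first entry $k_0$ on arrival at position $n_i$.
\end{itemize}

Suppose that $C_i$ contains $e$, and run this program on the state $\mathrm{in}(e,C_i)$. At a signal in position $n_{i'}$ with $i'\neq i$, the first entry of this state is not $k_0$, because the state indexed by $C_{i'}$ has first entry $k_0$. So the output in position $j$ has the form
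\begin{equation}\label{outputs}
\bigl(\delta_{j,n_i},\ z_j(e,C_i)\bigr),\qquad z_j(e,C_i)\in V .
\end{equation}
No backgrounds have been used so far.

\emph{Step 4: the backgrounds.} Let $e_i^{\mathrm{bot}},e_i^{\mathrm{top}},e_i^{\mathrm{left}},e_i^{\mathrm{right}}$ be the sides of $C_i$. For $0\leq j<N$ define
\begin{align*}
\mu(j,n_i)&=z_j(e_i^{\mathrm{top}},C_i)-z_j(e_i^{\mathrm{bot}},C_i),\\
\nu(n_i,j)&=z_j(e_i^{\mathrm{right}},C_i)-z_j(e_i^{\mathrm{left}},C_i),
\end{align*}
and let all other values of $\mu$ and $\nu$ be $0$. Choose an odd integer $M\geq N$, and take the four sequences of backgrounds given by Proposition \ref{mask}.

\emph{Step 5: the words.} The word of an edge $e$ consists of its initial end word, then a word of dormant letters, and then the reverse of its terminal end word. The dormant letters are
\[
\begin{array}{lll}
(\iota^e_{[p]},\,g_p^{\mathrm{bot}})\ \text{ or }\ (\iota^e_{[p]},\,g_p^{\mathrm{top}}), & 0\leq p<NM, & \text{for a bottom or top edge,}\\[4pt]
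(\iota^e_{q},\,g_q^{\mathrm{left}})\ \text{ or }\ (\iota^e_{q},\,g_q^{\mathrm{right}}), & 0\leq q<N, & \text{for a left or right edge.}
\end{array}
\]
These words are reduced: end words are reduced, keys are not dormant, and consecutive backgrounds are distinct. Properties (1) and (2) hold by construction.

\emph{Step 6: the diagrams.} Fix a square $C_i$, with its four corner diagrams in place. Let $e$ be a side of $C_i$. By Lemma \ref{onestep}, reflected or transposed as necessary, there is a strip of thickness $2$ along the dormant part of $e$ which starts with $\mathrm{in}(e,C_i)$ and ends with $\mathrm{out}(e,C_i)$. It therefore fits between the two corner diagrams.

The inner side of this strip is a word of active letters. Their first two entries are the outputs \eqref{outputs}, each repeated $M$ times if $e$ is horizontal. Their backgrounds are those of the dormant letters of $e$. By the definition of $\mu$ and $\nu$, the inner sides of the four strips are exactly the four words of Proposition \ref{mask}, for
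\[
n=n_i,\qquad z_j=z_j(e_i^{\mathrm{bot}},C_i),\qquad z'_q=z_q(e_i^{\mathrm{left}},C_i).
\]
That proposition fills the center, and (3) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{bmw} and Corollary \ref{simple}, $\Lambda_d$ is a simple torsion-free uniform lattice. It remains to embed $\Gamma$.

Subdivide each square of $X$ according to its diagram from Proposition \ref{labeling}, and lift to $T\times T'$. By (1), the result is a product $\widehat T\times\widehat T'$ of subdivisions of the two trees. It carries a $\Gamma$-invariant labeling of its edges by generators of $\Delta$, and the labels around each square form a defining relator.

Fix a vertex $o$ of $T\times T'$. Since $\widehat T\times\widehat T'$ is simply connected, reading the labels along edge paths from $o$ gives a well-defined map $\Psi$ from its vertex set to $\Delta$. We identify $\Delta$ with the vertex set of $T_d\times T_d$. As the labeling is invariant, $\varphi(\gamma)=\Psi(\gamma o)$ defines a homomorphism $\varphi\colon\Gamma\to\Delta$, and
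\[
\Psi(\gamma w)=\varphi(\gamma)\Psi(w)
\]
for all vertices $w$. An edge path in $T\times T'$ from $o$ to $\gamma o$ has an even number of horizontal edges and an even number of vertical edges. So (1) shows that $\varphi(\Gamma)\subset\Delta^+=\Lambda_d$.

The map $\Psi$ sends horizontal edges to horizontal edges and vertical edges to vertical edges. Hence it is a product of two maps $\Psi_1\colon\widehat T\to T_d$ and $\Psi_2\colon\widehat T'\to T_d$. On the copy of $\widehat T$ through $o$, the edges at any vertex have distinct labels, by (2) and because the words are reduced. So $\Psi_1$ is locally injective. A locally injective map of trees is injective, and the same applies to $\Psi_2$. Thus $\Psi$ is an embedding onto a product of subtrees.

If $\varphi(\gamma)=1$, then $\Psi(\gamma o)=\Psi(o)$. So $\gamma o=o$, and $\gamma=1$ because $\Gamma$ acts freely. Hence $\varphi$ is injective.

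Finally, the subtree $\Psi_1(\widehat T)$ has vertices of valence $2$, so it misses a half-tree of $T_d$. It is invariant under $\varphi(\Gamma)$. Therefore $\varphi(\Gamma)$ does not act cocompactly on $T_d$, and it has infinite index in $\Lambda_d$.
\end{proof}

\section{Incommensurable universal lattices and the bound on the valence}\label{sec:consequences}

\begin{proof}[Proof of Corollary \ref{cor}]
Part (1) is Theorem \ref{main} with $\Gamma=\Lambda_d$.

For (2) we vary the tiles (T4). Since $|F|\geq 4d/5$, the set $F\times F$ contains at least $d^2/9$ disjoint blocks of size $2\times2$ which avoid the copy of $\mathcal R$. Each block can be taken either as one tile or as four singletons, and we fill the rest of $F\times F$ with singletons. This gives at least $2^{d^2/9}$ structure sets. By Theorem \ref{main}, the corresponding lattices are all simple, and they all embed in one another.

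Two infinite simple groups are commensurable only if they are isomorphic. By Theorem \ref{BMZ} and Corollary \ref{simple}, isomorphic lattices in our family have isomorphic quotient complexes. We bound the number of structure sets with a given quotient complex, as in \cite[\S3]{LLM23}. The complex consists of four vertices arranged in a cycle, with $d$ edges joining each consecutive pair, together with the squares. The structure set can be read off once we choose a base vertex, the horizontal direction, and a labeling by $\Sigma$ of each of the four sets of edges. There are at most $8(d!)^4$ such choices. So the number of commensurability classes is at least
\[
\frac{2^{d^2/9}}{8(d!)^4}\geq 2^{d^2/10}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Suppose that $\Lambda_d$ acts non-trivially on a tree $S$ whose valences are less than $d$. The group $\Lambda_d$ is finitely generated, and it has no non-trivial finite quotient. So it fixes no vertex, since vertex stabilizers in $\Aut(S)$ are profinite. It also preserves no edge. It has no subgroup of index $2$ and no non-trivial homomorphism to $\Z$. So if it preserved an end or a pair of ends, all its elements would be elliptic, and it would fix a vertex.

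Let $H_1$ and $H_2$ be the closures of the two projections of $\Lambda_d$ to $\Aut(T_d)$. They act cocompactly on $T_d$, so they are compactly generated, and $\Lambda_d$ is a cocompact lattice in $H_1\times H_2$. By Theorem \ref{Shalom}, after replacing $S$ with an invariant subtree, the action factors through a continuous homomorphism $H\to\Aut(S)$, where $H$ is one of the $H_i$. Let $J$ be its kernel.

Fix a vertex $w$ of $T_d$. The local action of $H_w$ at $w$ is $\Alt(d)$ or $\Sym(d)$, by Corollary \ref{simple}. The local action of $J_w$ is a normal subgroup of it, so it is either trivial or transitive.

Suppose it is transitive. Then $J$ is locally transitive at every vertex in the class of $w$ in the bipartition of $T_d$. Hence $J$ is transitive on the other class, and it is cocompact in $H$. The group $H/J$ is then profinite, so $\Lambda_d$ acts trivially on the subtree. This is a contradiction.

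Suppose it is trivial. Then the compact subgroup $H_w/J_w$ of $\Aut(S)$ has $\Alt(d)$ or $\Sym(d)$ as a continuous quotient. A compact subgroup of $\Aut(S)$ preserves a vertex or an edge. Its action on each ball around that vertex or edge is an iterated extension of subgroups of products of copies of $\Sym(d-1)$. So the composition factors of its continuous finite quotients have order at most $(d-1)!$. But $|\Alt(d)|>(d-1)!$, which is again a contradiction. This proves the first statement.

If $d\leq e$, then $\Lambda_d$ embeds in $\Lambda_e$ by Theorem \ref{main}. If $d>e$, then $\Lambda_d$ has no non-trivial action on $T_e\times T_e$ which preserves the factors, so it does not embed in $\Lambda_e$. The last statement follows in the same way, because a tree with a cocompact group action has bounded valence.
\end{proof}

\begin{remark}
We do not know the smallest $d$ for which $\Aut(T_d)\times\Aut(T_d)$ has a universal lattice. Our method also does not apply to the Baumslag--Solitar complexes. It would be interesting to know for which of the complexes in Verma's theorem there is a single lattice containing a finite index subgroup of every torsion-free lattice.
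\end{remark}

\end{document}
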